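\documentclass{amsart}

\usepackage{amssymb,latexsym,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\oD}{\overline{D}}

\begin{document}

\title[Sharp Sobolev regularity]{Sharp Sobolev regularity of the Bergman projection on convex domains and domains with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}


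\begin{abstract}
On every bounded convex domain in $\CC^n$, with no assumption on the boundary, the Bergman projection and the $\dbar$-Neumann operator are bounded on the Sobolev space $W^s$ for $0\le s<1$. The same is true on piecewise strictly pseudoconvex domains, where the canonical solution of the $\dbar$-equation also gains half a derivative. For the Bergman projection the range is sharp in both classes when $n\ge2$: it is unbounded on $W^1$ of the intersection of two balls.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup and Background}

Let $\Omega\subset\CC^n$ be bounded and pseudoconvex. For $0\le q\le n$, the Bergman projection on $(0,q)$-forms is the orthogonal projection
\[
\cB:L^2_{(0,q)}(\Omega)\to\ker\dbar .
\]
For $q=0$ its range consists of the square integrable holomorphic functions. For $q\ge1$, the $\dbar$-Neumann operator $N$ is the inverse of $\dbar\dbar^*+\dbar^*\dbar$, and $\cS=\dbar^*N$ is the canonical solution operator of the $\dbar$-equation. We put $\cS=0$ on functions. The $L^2$ norms of these operators are bounded in terms of the diameter of $\Omega$. One has $\cS\cB=\cS$, $\cB\cS=0$, and
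\begin{equation}
\label{hodge}
\begin{aligned}
&\cS\dbar=I-\cB,\quad \cS^*=N\dbar &&\text{on }\operatorname{Dom}\dbar,\\
&\dbar\cS=\cB,\quad \cS^*=\dbar N,\quad N=\cS^*\cS+\cS\cS^* &&\text{for }q\ge1.
\end{aligned}
\end{equation}
See \cite[Chapter 4]{CS01} or \cite[Chapter 2]{Str10}.

A basic question is whether these operators preserve the $L^2$ Sobolev spaces $W^s(\Omega)$. By Kohn's theorem they do so for all $s\ge0$ when $\Omega$ is smooth and strictly pseudoconvex, see \cite[Chapter 5]{CS01}. Boas and Straube \cite{BS91} reached the same conclusion for smooth domains with a defining function that is plurisubharmonic on the boundary, and in particular for smooth convex domains.

Much less is known in the presence of boundary singularities. On the Hartogs triangle, $\cB$ does not preserve $W^1$; Chen \cite{Che17} recovered Sobolev estimates there by weighting the target space, and Edholm and McNeal \cite{EM20} obtained unweighted estimates in $W^{1,p}$ for certain $p<2$. These results rest on explicit kernels, and those of \cite{CS11} rest on a product structure. For general classes of non-smooth domains, the known estimates stop at $s=1/2$. On a Lipschitz domain with a plurisubharmonic Lipschitz defining function, $\cB$ and $N$ are bounded on $W^{1/2}$, by the work of Bonami and Charpentier \cite{BC88} and of Michel and Shaw \cite{MS01}; see also \cite{BC00}. On piecewise smooth strictly pseudoconvex domains, subelliptic $1/2$-estimates were proved by Henkin, Iordan and Kohn \cite{HIK96} and by Michel and Shaw \cite{MS98}. To our knowledge, no exponent larger than $1/2$ was known to work for all convex domains, or for all piecewise strictly pseudoconvex domains, in any dimension $n\ge2$.

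The Dirichlet problem suggests that convexity should give more. Kadlec \cite{Kad64} showed that the Green operator of a bounded convex domain maps $L^2$ into $W^2$, see also \cite[Chapter 3]{Gri85}. For $n=1$ this implies that $\cB$ preserves $W^1$. For $n\ge2$ the $\dbar$-Neumann boundary conditions are not elliptic, and that argument does not apply.

\subsection{Results}

We determine the Sobolev exponents for which the Bergman projection is bounded on all convex domains. The proof uses convexity only through the following property.

\begin{definition}
\label{admissible}
A bounded domain $\Omega\subset\CC^n$ is \textit{admissible} if there are a neighborhood $U$ of $\partial\Omega$, a Lipschitz function $\rho:U\to\RR$ with $\Omega\cap U=\{\rho<0\}$, a smooth real vector field $X$ on $\CC^n$, and constants $A,\lambda\ge0$, such that
\begin{enumerate}
\item[(i)] $X\rho\ge1$ almost everywhere on $U$;
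\item[(ii)] the function
\[
(z,w)\mapsto\rho(z+\overline{w})+A\abs{w}^2-\lambda\abs{z}^2
\]
is plurisubharmonic on $\{(z,w)\in\CC^n\times\CC^n\,:\,z+\overline{w}\in U\}$.
\end{enumerate}
It is \textit{strictly admissible} if one can take $\lambda>0$.
\end{definition}

We call a domain \textit{piecewise strictly pseudoconvex} if it is the intersection of finitely many bounded strictly pseudoconvex $C^2$ domains, and if at each of its boundary points the outer normals of the boundaries through that point lie in an open half-space. Real transversality is enough for this, and the corners may have complex tangents. All bounded convex domains are admissible, and all piecewise strictly pseudoconvex domains are strictly admissible (Lemma \ref{examples}).

We write $\norm{\cdot}_s$ for the norm of $W^s(\Omega)$, the space of restrictions to $\Omega$ of elements of $W^s(\CC^n)$. The $L^2$ norm and inner product are $\norm{\cdot}$ and $(\cdot,\cdot)$. Forms are measured and differentiated coefficientwise. Our main result is the following.

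\begin{theorem}
\label{main}
Let $\Omega\subset\CC^n$ be a bounded convex domain, a piecewise strictly pseudoconvex domain, or any other admissible domain. Then for every $0\le s<1$ the Bergman projection $\cB$ is bounded on $W^s_{(0,q)}(\Omega)$, $0\le q\le n$. The operators $N$, $\dbar N$ and $\dbar^*N$ on $(0,q)$-forms, $1\le q\le n$, are bounded in the same norms.
\end{theorem}

In contrast with the planar convex case, the exponent $s=1$ cannot be included. It already fails on a domain that is both convex and piecewise strictly pseudoconvex.

\begin{theorem}
\label{sharp}
Let $\Omega\subset\CC^n$, $n\ge2$, be the intersection of two balls whose boundaries meet transversally, and let $s\ge0$. Then the Bergman projection on functions is bounded on $W^s(\Omega)$ if and only if $s<1$.
\end{theorem}

The endpoint estimate does hold for data that vanish on the boundary, and this is the main step in the proof of Theorem \ref{main}. Let $W^1_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $W^1(\Omega)$, and put $\partial_k=\partial/\partial z_k$ and $\dbar_k=\partial/\partial\overline{z}_k$.

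\begin{theorem}
\label{zero}
On an admissible domain, $\cB$, $\cS$ and $\cS^*$ are bounded from $W^1_0$ to $W^1$ in every degree. On a bounded convex domain, every function $f\in W^1_0(\Omega)$ satisfies
\begin{equation}
\label{contraction}
\norm{\partial_k\cB f}\le\norm{\dbar_kf},\qquad k=1,\dots,n.
\end{equation}
\end{theorem}

In the strict case, Kohn's gain of half a derivative persists as long as the target exponent stays below $1$.

\begin{theorem}
\label{gain}
On a strictly admissible domain, $\dbar^*N$ is bounded from $W^s_{(0,q)}(\Omega)$ to $W^{s+1/2}_{(0,q-1)}(\Omega)$ for $0\le s<1/2$ and $1\le q\le n$.
\end{theorem}

\begin{remark}
For fixed $w\in\Omega$, the Bergman kernel $B(\cdot,w)$ is the projection of a test function. Hence it lies in $W^1(\Omega)$ on every bounded convex domain. No larger exponent works for all of them: at an obtuse vertex of a planar polygon, with angle $\alpha$ close to $\pi$, the kernel behaves like $z^{\pi/\alpha-1}$. On the intersection of two balls in $\CC^2$, the asymptotics of the kernel were studied by Barrett and Vassiliadou \cite{BV03}. Our proof of Theorem \ref{sharp} does not use the kernel.
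\end{remark}

\begin{remark}
A plurisubharmonic Lipschitz defining function alone gives nothing beyond $s=1/2$. Let $\Omega$ be the image of the unit disc under a map $\Phi$ with $\Phi'(z)=1+\frac1{10}\sum_{k\ge1}k^{-2}z^{2^k}$. Then $\Phi$ is bi-Lipschitz, and $\abs{\Phi^{-1}}^2-1$ is subharmonic in $\Omega$, Lipschitz, and comparable to minus the boundary distance. The kernel $B(\cdot,\Phi(0))$ is a multiple of $1/(\Phi'\circ\Phi^{-1})$, which is in no $W^s$ with $s>1/2$.
\end{remark}

\subsection{Organization and Outline}

The Morrey--Kohn--H\"ormander identity controls only the derivatives $\dbar_j$. In section \ref{sec2} we adjoin $\partial_k$ to the Dolbeault complex, so that the identity controls this derivative as well. Condition (ii) gives a lower bound for the new boundary term. This step is suggested by Berndtsson's theorem on the variation of Bergman kernels \cite{Ber06}, which Xiong \cite{Xio24} used to show that the logarithm of the diagonal Bergman kernel of a convex domain is convex. It is also a complex analogue of the identity behind Kadlec's theorem.

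In section \ref{sec3} we deduce Theorem \ref{zero}. In section \ref{sec4} we write an arbitrary form as a sum of test forms and terms whose projections are explicit. This adapts a construction of Bell \cite{Bel81} to a boundary whose curvature is only a measure. Theorems \ref{main} and \ref{gain} follow in section \ref{sec5}. In section \ref{sec6} we prove Theorem \ref{sharp} by a scaling argument, in the spirit of Barrett's work on worm domains \cite{Bar92}.

\section{Add a Conjugate Variable}
\label{sec2}

\subsection{Admissible Domains}

We begin with the two main examples.

\begin{lemma}
\label{examples}
Bounded convex domains are admissible with $A=\lambda=0$. Piecewise strictly pseudoconvex domains are strictly admissible.
\end{lemma}

\begin{proof}
If $\Omega$ is convex, assume $0\in\Omega$ and let $p$ be its Minkowski functional. Take $\rho=p-1$ and let $X$ be twice the Euler field. Then $X\rho=2p\ge1$ near $\partial\Omega$. The function $\rho(z+\overline w)$ is convex, and therefore plurisubharmonic.

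Now let $\Omega=\bigcap_i\Omega_i$ be piecewise strictly pseudoconvex. Choose strictly plurisubharmonic $C^2$ defining functions $\rho_i$ on neighborhoods of the sets $\overline{\Omega}_i$. For some $\lambda>0$ and $C,A<\infty$, the complex Hessian of $\rho_i(z+\overline w)$ in a direction $(t,t')$ is at least
\[
2\lambda\abs{t}^2-C\abs{t}\abs{t'}\ge\lambda\abs{t}^2-A\abs{t'}^2 .
\]
Thus each $\rho_i$ satisfies (ii), and so does $\rho=\max_i\rho_i$. By the condition on the normals, (i) holds near each boundary point with a constant vector field. A partition of unity produces $X$.
\end{proof}

\begin{lemma}
\label{geometry}
Let $\Omega$ be admissible and put $d=2n$.
\begin{enumerate}
\item[(a)] Near each boundary point, in suitable orthonormal real coordinates $(x',x_d)$, the domain coincides with $\{x_d>\varphi(x')\}$. Here $\varphi$ is a compactly supported Lipschitz function on $\RR^{d-1}$, and $\nabla^2\varphi\ge-C_0I$ in the sense of distributions for some $C_0\ge0$.
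\item[(b)] There are smooth strictly pseudoconvex open sets $\Omega_\epsilon\Subset\Omega$ which contain any given compact subset of $\Omega$ for small $\epsilon$. Near their boundaries they have smooth defining functions $\rho_\epsilon$ satisfying {\rm(ii)} with the same $A$ and $\lambda$, as well as $X\rho_\epsilon\ge1/2$ and $\abs{\nabla\rho_\epsilon}\le C$.
\end{enumerate}
In particular, $\Omega$ is Lipschitz and pseudoconvex.
\end{lemma}

\begin{proof}
(a) Restricting (ii) to the complex lines $\zeta\mapsto(z+\zeta v,\zeta\overline v)$, we find that the real Hessian of $\rho$ is at least $-AI$. By (i), we can choose coordinates in which $\partial\rho/\partial x_d\le-c<0$ near the given point. So $\Omega$ is locally the region above the graph of a Lipschitz function $\varphi$. At the midpoint of the two boundary points $(x'\pm y,\varphi(x'\pm y))$ we have $\rho\le C\abs{y}^2$. It follows that
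\[
\varphi(x'+y)+\varphi(x'-y)-2\varphi(x')\ge-C'\abs{y}^2,
\]
which is a lower bound for $\nabla^2\varphi$. Multiplication by a non-negative smooth cutoff preserves such a bound, with another constant.

(b) Let $L$ be the Lipschitz constant of $\rho$, and let $\chi_\epsilon\ge0$ be a mollifier supported in the ball of radius $\epsilon$. On a neighborhood $U'\Subset U$ of $\partial\Omega$, put
\[
\rho_\epsilon=\rho*\chi_\epsilon+\epsilon\abs{z}^2+(L+1)\epsilon .
\]
This function is strictly plurisubharmonic and satisfies (ii). Moreover $\rho<\rho_\epsilon\le\rho+C\epsilon$ and $X\rho_\epsilon\ge1-C\epsilon$. For small $\epsilon$, take $\Omega_\epsilon=\Omega\setminus\{z\in U':\rho_\epsilon(z)\ge0\}$.
\end{proof}

\textit{From here through subsection \ref{smoothcase}, $\Omega$ and $\rho$ stand for one of the $\Omega_\epsilon$ and $\rho_\epsilon$. The constants implied by $\lesssim$ do not depend on $\epsilon$.}

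By Kohn's theorem, $N$ then preserves $C^\infty(\overline\Omega)$. Let $dS$ be surface measure divided by $\abs{\nabla\rho}$, and let $\norm{\cdot}_{\partial\Omega}$ be the norm of $L^2(dS)$. Since $X\rho\ge1/2$, the divergence theorem gives
\begin{equation}
\label{trace}
\norm{u}_{\partial\Omega}^2\le2\int_\Omega\operatorname{div}(\abs{u}^2X)\lesssim\norm{u}\norm{u}_1 .
\end{equation}

\subsection{Integration by Parts}

Fix $k\in\{1,\dots,n\}$. Consider the commuting vector fields
\[
D_0=\partial_k,\qquad D_j=\dbar_j\quad(1\le j\le n),
\]
and their conjugates $\oD_0=\dbar_k$ and $\oD_j=\partial_j$. We adjoin a new generator $\theta=\theta^0$ to the generators $\theta^j=d\overline z_j$, and declare $\theta^0,\dots,\theta^n$ orthonormal. An \textit{enlarged form} is a smooth function on $\overline\Omega$ with values in the resulting exterior algebra. Let $\iota_a$ be the adjoint of $\theta^a\wedge$, and put
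\[
D=\sum_{a=0}^n\theta^a\wedge D_a .
\]

This is the $\dbar$-operator in the variables $(z,w)\in\CC^n\times\CC$, acting on forms whose coefficients depend only on $z+\overline we_k$. Likewise $(\oD_aD_b\rho)$ is the complex Hessian of $\rho(z+\overline we_k)$. So (ii) gives
\begin{equation}
\label{hessian}
\sum_{a,b=0}^n(\oD_aD_b\rho)\,t_a\overline{t}_b\ge\lambda\sum_{j=1}^n\abs{t_j}^2-A\abs{t_0}^2,\qquad t\in\CC^{n+1}.
\end{equation}

For $\kappa\ge0$, a subscript $(\kappa)$ on a norm or an inner product indicates the weight $e^{-\kappa\abs{z}^2}$. The formal adjoint of $D$ for this weight is
\[
D^\dagger_\kappa=\sum_a\iota_aE_a,\qquad E_a=-\oD_a+\kappa\,\oD_a(\abs{z}^2).
\]
We write $D^\dagger$ when $\kappa=0$. If $\omega$ satisfies the boundary condition
\begin{equation}
\label{bc}
\sum_a(\oD_a\rho)\,\iota_a\omega=0\quad\text{on }\partial\Omega,
\end{equation}
then $(D\eta,\omega)_{(\kappa)}=(\eta,D^\dagger_\kappa\omega)_{(\kappa)}$ for all enlarged forms $\eta$. The usual proof of the Morrey--Kohn--H\"ormander identity carries over, as we now check.

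\begin{lemma}
\label{MKH}
Let $\omega$ be an enlarged form of degree $m\ge1$ satisfying \eqref{bc}. Then
\begin{multline*}
\sum_a\norm{D_a\omega}_{(\kappa)}^2+\kappa m\norm{\omega}_{(\kappa)}^2+\int_{\partial\Omega}\Big(\lambda\sum_{j=1}^n\abs{\iota_j\omega}^2-A\abs{\iota_0\omega}^2\Big)e^{-\kappa\abs{z}^2}dS\\
\le\norm{D\omega}_{(\kappa)}^2+\norm{D^\dagger_\kappa\omega}_{(\kappa)}^2 .
\end{multline*}
\end{lemma}

\begin{proof}
Write $\omega_a=\iota_a\omega$. Pointwise,
\[
\abs{D\omega}^2=\sum_a\abs{D_a\omega}^2-\sum_{a,b}\langle D_b\omega_a,D_a\omega_b\rangle .
\]
The commutator $[D_b,E_a]$ is $\kappa$ if $a=b$ and is $0$ otherwise. Integrating by parts twice, we obtain
\begin{align*}
\norm{D^\dagger_\kappa\omega}_{(\kappa)}^2=\sum_{a,b}(D_bE_a\omega_a,\omega_b)_{(\kappa)}
&=\kappa m\norm{\omega}_{(\kappa)}^2+\sum_{a,b}(D_b\omega_a,D_a\omega_b)_{(\kappa)}\\
&\quad-\int_{\partial\Omega}\sum_{a,b}(\oD_a\rho)\langle D_b\omega_a,\omega_b\rangle e^{-\kappa\abs{z}^2}dS .
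\end{align*}
Let $\omega_{a,K}$ be the coefficients of $\omega_a$. By \eqref{bc}, the function $\sum_a(\oD_a\rho)\omega_{a,K}$ vanishes on $\partial\Omega$, and the field $\sum_b\overline{\omega_{b,K}}D_b$ is tangential. Apply the field to the function and sum over $K$. This gives
\[
-\sum_{a,b}(\oD_a\rho)\langle D_b\omega_a,\omega_b\rangle=\sum_{a,b}(\oD_aD_b\rho)\langle\omega_a,\omega_b\rangle\quad\text{on }\partial\Omega .
\]
Now add $\norm{D\omega}_{(\kappa)}^2$ and use \eqref{hessian} for each $K$.
\end{proof}

\subsection{Lift the Forms}

Let $\vartheta=-\sum_{j\ge1}\iota_j\partial_j$ be the formal adjoint of $\dbar$, and put $\nu=\sum_{j\ge1}(\partial_j\rho)\iota_j$. Let $\cD$ consist of the $(0,q)$-forms in $C^\infty(\overline\Omega)$ with $\nu h=0$ on $\partial\Omega$. These are the smooth forms in the domain of $\dbar^*$, together with all smooth functions.

Given $h\in\cD$, the enlarged form $\theta\wedge h$ usually violates \eqref{bc}. We correct it by a $\dbar$-closed form.

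\begin{lemma}
\label{lift}
For each $h\in\cD$ of degree $q$ there is a $(0,q+1)$-form $\gamma\in C^\infty(\overline\Omega)$ such that $\omega=\gamma+\theta\wedge h$ satisfies \eqref{bc}, and both $\gamma$ and $\tau=\vartheta\gamma-\dbar_kh$ are $\dbar$-closed. Moreover,
\begin{equation}
\label{Domega}
D\omega=\theta\wedge(\partial_k\gamma-\dbar h),\qquad D^\dagger\omega=\tau-\theta\wedge\vartheta h,
\end{equation}
and for every $(0,q)$-form $g\in C^\infty(\overline\Omega)$,
\begin{equation}
\label{pairing}
(\tau,g)=(\gamma,\dbar g)+(h,\partial_kg).
\end{equation}
In particular,
\begin{equation}
\label{tau}
\norm{\tau}^2=(h,\partial_k\tau).
\end{equation}
\end{lemma}

\begin{proof}
Since $\nu h=0$ on $\partial\Omega$, condition \eqref{bc} says that $\nu\gamma=-(\dbar_k\rho)h$ there. It is satisfied by any smooth $\gamma_0$ that equals $-(\dbar_k\rho)\abs{\dbar\rho}^{-2}\,\dbar\rho\wedge h$ near the boundary. Put $\tau_0=\vartheta\gamma_0-\dbar_kh$ and
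\[
\gamma=\gamma_0-\cS\dbar\gamma_0-N\dbar\tau_0,
\]
where forms of degree greater than $n$ are zero. The last two terms belong to $\cD$, so the boundary condition is preserved. By \eqref{hodge}, we have $\dbar\gamma=0$ and $\tau=\cB\tau_0$.

The formulas \eqref{Domega} follow from the definitions, and \eqref{pairing} is the identity $(D^\dagger\omega,g)=(\omega,Dg)$. Taking $g=\tau$ gives \eqref{tau}.
\end{proof}

\begin{definition}
For each $h\in\cD$ and each $k$, we fix forms $\gamma_k(h)$, $\tau_k(h)$ and $\omega_k(h)$ as in Lemma \ref{lift}, all of them zero when $h=0$. We call $\omega_k(h)$ the \textit{lift} of $h$, and we put
\[
[h]^2=\norm{h}_1^2+\sum_{k=1}^n\big(\norm{\gamma_k(h)}^2+\norm{\tau_k(h)}^2\big).
\]
\end{definition}

\section{Estimate the Operators on Test Forms}
\label{sec3}

\subsection{The Estimate for a Lift}

We have no bound for $\partial_k\gamma$. However, when Lemma \ref{MKH} is applied to a lift, the square of its norm occurs on both sides with coefficient one, and it cancels.

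\begin{lemma}
\label{key}
If $h\in\cD$ and $\dbar h\in\cD$, then
\[
[h]\lesssim\norm{h}+\norm{\vartheta h}+[\dbar h]+\sum_k\norm{\tau_k(h)} .
\]
\end{lemma}

\begin{proof}
Fix $k$, and write $\omega=\gamma+\theta\wedge h$ for $\omega_k(h)$ and $\omega'$ for $\omega_k(\dbar h)$. Choose $R$, independent of $\epsilon$, with $\abs{z}\le R$ on $\Omega$, and take $\kappa=1/(8R^2)$. Since $\abs{D^\dagger_\kappa\omega-D^\dagger\omega}\le\sqrt2\,\kappa R\abs{\omega}$, we have
\[
\abs{D^\dagger_\kappa\omega}^2\le2\abs{D^\dagger\omega}^2+\tfrac{\kappa}{2}\abs{\omega}^2 .
\]
Insert this and \eqref{Domega} in Lemma \ref{MKH}, and cancel $\norm{\partial_k\gamma}_{(\kappa)}^2$. The result is
\begin{multline*}
\sum_a\norm{D_ah}_{(\kappa)}^2+\tfrac\kappa2\norm{\omega}_{(\kappa)}^2\\
\le\norm{\dbar h}_{(\kappa)}^2-2\operatorname{Re}(\partial_k\gamma,\dbar h)_{(\kappa)}+2\norm{D^\dagger\omega}_{(\kappa)}^2+A\norm{h}_{\partial\Omega}^2 .
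\end{multline*}
Because $\dbar\gamma=0$, we have $D\gamma=\theta\wedge\partial_k\gamma$. Because $\omega'$ satisfies \eqref{bc}, it follows that
\[
\abs{(\partial_k\gamma,\dbar h)_{(\kappa)}}=\abs{(D\gamma,\omega')_{(\kappa)}}=\abs{(\gamma,D^\dagger_\kappa\omega')_{(\kappa)}}\lesssim\norm{\gamma}\,[\dbar h].
\]
The weight lies between $e^{-1/8}$ and $1$. We sum over $k$ and use \eqref{trace} to get
\[
[h]^2\lesssim[\dbar h]^2+[h][\dbar h]+\norm{\vartheta h}^2+\sum_k\norm{\tau_k(h)}^2+\norm{h}[h].
\]
The lemma follows, since $[h]$ is finite.
\end{proof}

\subsection{The Proof on Smooth Domains}
\label{smoothcase}

The term $\tau_k(h)$ is easy to estimate for our operators, because $\partial_k$ preserves $\dbar$-closed forms.

\begin{proposition}
\label{smooth}
For every $(0,q)$-form $f\in C_c^\infty(\Omega)$,
\begin{equation}
\label{W10}
\norm{\cB f}_1+\norm{\cS f}_1+\norm{\cS^*f}_1\lesssim\norm{f}_1 .
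\end{equation}
If $A=0$ and $q=0$, then \eqref{contraction} holds.
\end{proposition}

\begin{proof}
First take $h=\cB f=f-\cS\dbar f$. This form lies in $\cD$ and satisfies $\dbar h=0$ and $\vartheta h=\vartheta f$. Let $\tau=\tau_k(h)$. As $\partial_k\tau$ is $\dbar$-closed, \eqref{tau} gives
\[
\norm{\tau}^2=(\cB f,\partial_k\tau)=(f,\partial_k\tau)=-(\dbar_kf,\tau).
\]
Hence $\norm{\tau}\le\norm{\dbar_kf}$, and Lemma \ref{key} yields
\begin{equation}
\label{Bf}
[\cB f]\lesssim\norm{f}_1 .
\end{equation}
If $A=0$ and $q=0$, Lemma \ref{MKH} with $\kappa=0$ gives $\norm{\partial_k\gamma}^2+\norm{\partial_kh}^2\le\norm{\partial_k\gamma}^2+\norm{\tau}^2$. This proves \eqref{contraction}.

Next take $h=\cS f$, with $q\ge1$. Then $h\in\cD$, $\vartheta h=0$, and $\dbar h=\cB f\in\cD$. Since $h$ is orthogonal to $\ker\dbar$, \eqref{tau} shows that $\tau_k(h)=0$. By Lemma \ref{key} and \eqref{Bf}, we get $[\cS f]\lesssim\norm{f}_1$.

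Finally take $h=\cS^*f=N\dbar f$. Then $h\in\cD$, $\dbar h=0$, and $\vartheta h=f-\cB f$. Let $\tau=\tau_k(h)$ and $g=\cS\tau$, so that $g$ is smooth, $\dbar g=\tau$, and $\norm{g}\lesssim\norm{\tau}$. We use \eqref{tau} for $h$, and then \eqref{pairing} for $\cB f$:
\begin{align*}
\norm{\tau}^2=(h,\dbar\partial_kg)&=(f-\cB f,\partial_kg)\\
&=-(\dbar_kf,g)-(\tau_k(\cB f),g)+(\gamma_k(\cB f),\tau).
\end{align*}
By \eqref{Bf}, this gives $\norm{\tau}\lesssim\norm{f}_1$. One more application of Lemma \ref{key} finishes the proof.
\end{proof}

When $\lambda>0$, the boundary term in Lemma \ref{MKH} gives two further estimates.

\begin{proposition}
\label{smoothgain}
Suppose $\lambda>0$ and $q\ge1$. For all $(0,q)$-forms $f\in C_c^\infty(\Omega)$ and $G\in C^\infty(\CC^n)\cap W^1(\CC^n)$, and for $1\le m\le n$,
\begin{equation}
\label{half}
\norm{\cS f}_1^2\lesssim\norm{f}\norm{f}_1,\qquad
\norm{\cS\partial_mG}^2\lesssim\norm{G}_{L^2(\CC^n)}\norm{G}_{W^1(\CC^n)} .
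\end{equation}
\end{proposition}

\begin{proof}
For $u\in C^\infty(\overline\Omega)$, put $e(u)^2=\sum_j\norm{\dbar_ju}^2+\lambda\norm{u}_{\partial\Omega}^2$. Integration by parts and \eqref{trace} give
\begin{equation}
\label{parts}
\abs{(u,\partial_mG)}\lesssim e(u)\,\norm{G}_{L^2(\CC^n)}^{1/2}\norm{G}_{W^1(\CC^n)}^{1/2}.
\end{equation}
Let $u=\cS^*g=N\dbar g$, where $g$ is a test form of degree $q-1$. Lemma \ref{MKH} with $\omega=u$ and $\kappa=0$ is the classical estimate $e(u)\le\norm{\vartheta u}\le\norm{g}$. Together with \eqref{parts}, it proves the second inequality by duality.

For the first inequality, apply Lemma \ref{MKH} with $\kappa=0$ to the lift $\omega=\gamma+\theta\wedge h$ of $h=\cS f$. We saw above that $\tau_k(h)$ and $\vartheta h$ vanish, so $D^\dagger\omega=0$. Since $\partial_k\gamma$ is $\dbar$-closed,
\[
(\partial_k\gamma,\dbar h)=(\partial_k\gamma,\cB f)=(\partial_k\gamma,f)=-(\gamma,\dbar_kf).
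\]
Therefore
\[
e(\gamma)^2+\sum_a\norm{D_ah}^2\le\norm{f}^2+2\abs{(\gamma,\dbar_kf)}+A\norm{h}_{\partial\Omega}^2 .
\]
On $\CC^n$ we can write $\dbar_kf=\sum_m\partial_mG_m$ with $G_m=4\dbar_m\dbar_k\Delta^{-1}f$. These are bounded Fourier multipliers applied to $f$. So \eqref{parts} gives $\abs{(\gamma,\dbar_kf)}\lesssim e(\gamma)\norm{f}^{1/2}\norm{f}_1^{1/2}$. Absorbing $e(\gamma)$ and summing over $k$, we obtain
\[
\norm{h}_1^2\lesssim\norm{f}\norm{f}_1+\norm{h}\norm{h}_1 .
\]
This suffices, because $\norm{h}\lesssim\norm{f}$.
\end{proof}

\subsection{Remove the Smoothness Assumption}

From now on $\Omega$ is again an admissible domain.

\begin{proposition}
\label{limit}
Propositions \ref{smooth} and \ref{smoothgain} hold on $\Omega$.
\end{proposition}

\begin{proof}
Let $\cB_\epsilon$ and $\cS_\epsilon$ be the operators of $\Omega_\epsilon$, preceded by restriction and followed by extension by zero. They are uniformly bounded on $L^2(\Omega)$. Fix $f\in L^2(\Omega)$.

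Any weak limit $h$ of a subsequence of $\cB_\epsilon f$, as $\epsilon\to0$, is $\dbar$-closed. For $\dbar$-closed $g\in L^2(\Omega)$ we have
\[
(f-\cB_\epsilon f,g)=\int_{\Omega\setminus\Omega_\epsilon}\langle f,g\rangle\to0 .
\]
Hence $h=\cB f$. For $q\ge1$, any weak limit $u$ of a subsequence of $\cS_\epsilon f$ therefore solves $\dbar u=\cB f$. It is also orthogonal to $\ker\dbar$, so $u=\cS f$.

Thus $\cB_\epsilon\to\cB$ and $\cS_\epsilon\to\cS$ in the weak operator topology, and consequently $\cS_\epsilon^*\to\cS^*$. The uniform estimates pass to the limit by weak lower semicontinuity on each relatively compact open subset of $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Combine Proposition \ref{limit} and Lemma \ref{examples} with the density of test forms in $W^1_0(\Omega)$.
\end{proof}

\section{Convert a Form to Test Forms}
\label{sec4}

\subsection{Regularize the Boundary}

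Let $\varphi$ be as in Lemma \ref{geometry}(a). Then $\mu=\Delta\varphi+dC_0$ is a positive measure on $\RR^{d-1}$, and it dominates the total variation of every second derivative of $\varphi$.

For a function $\chi$ on $\RR^{d-1}$, write $\chi_l(x')=2^{l(d-1)}\chi(2^lx')$. Fix an even test function $\chi\ge0$ with integral $1$, whose support is so small that
\[
\varphi_l=\varphi*\chi_l\quad\text{satisfies}\quad\abs{\varphi_l-\varphi}\le2^{-l}.
\]
The moments of order at most one of $\chi_0-\chi_{-1}$ vanish, so this difference is a finite sum of second derivatives of test functions. Choose a test function $\widetilde\chi\ge0$ that equals $1$ on their supports and on that of $\chi$. For $l\ge0$ put
\[
\beta_l=2^{-l}\mu*\widetilde\chi_l,\qquad\Sigma_l=\{0<x_d-\varphi(x')<2^{2-l}\}.
\]
The function $\beta_l$ measures how much the boundary bends at scale $2^{-l}$. Letting two derivatives fall on $\varphi$, we get
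\begin{equation}
\label{flat}
\begin{aligned}
\abs{\nabla^m(\varphi_l-\varphi_{l-1})}&\lesssim2^{l(m-1)}\beta_l&&(m\ge0),\\
\abs{\nabla^m\varphi_l}&\lesssim2^{l(m-1)}\beta_l&&(m\ge2).
\end{aligned}
\end{equation}
At a corner $\beta_l$ does not tend to zero, but the next lemma shows that it is small on average.

\begin{definition}
Let $j\ge0$ be an integer. A form $F\in C^\infty(\CC^n)$ is \textit{normalized at scale $j$} if $\norm{F}_{W^m(\CC^n)}\le2^{jm}$ for $m=0,1,2$.
\end{definition}

\begin{lemma}
\label{layer}
We have $\beta_l\lesssim1$. If $F$ is compactly supported and normalized at scale $j$, then for $l\ge j$ the function
\[
M_l=\beta_l\abs{F}+2^{-l}\abs{\nabla F}+4^{-l}\abs{\nabla^2F}
\]
satisfies $\norm{M_l}_{L^2(\Sigma_l)}\lesssim2^{j-l}$.
\end{lemma}

\begin{proof}
For a constant $C$ we have $2^l\beta_l=\operatorname{div}(\nabla\varphi*\widetilde\chi_l)+C$. Since $\nabla\varphi$ is bounded, $\beta_l\lesssim1$. Put $u_t(x')=\abs{F(x',\varphi(x')+t)}^2$. We integrate by parts in $x'$, and then use the fundamental theorem of calculus in $x_d$:
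\[
2^l\int\beta_lu_t\,dx'\lesssim\int(u_t+\abs{\nabla u_t})\,dx'\lesssim\sum_{m\le2}\int_{\CC^n}\big|\nabla^m\abs{F}^2\big|\lesssim4^j .
\]
Integration over $0<t<2^{2-l}$ gives $\int_{\Sigma_l}\beta_l^2\abs{F}^2\lesssim4^{j-l}$. The other two terms of $M_l$ are bounded by the normalization.
\end{proof}

\subsection{The Decomposition}

We now allow forms of mixed degree, on which all operators act degree by degree. Let $\cL=\dbar+\vartheta$. For a real function $u$,
\[
\cL(uF)=u\cL F+\sigma(du)F,\qquad\sigma(du)F=\dbar u\wedge F-\sum_{m=1}^n(\partial_mu)\iota_mF .
\]
Since $\sigma(du)^2=-\frac14\abs{\nabla u}^2$, this symbol is invertible wherever $du\ne0$.

\begin{proposition}
\label{bell}
Let $F$ be normalized at scale $j$. Then on $\Omega$ we can write
\[
F=\sum_{l\ge j}g_l+\cL\psi,\qquad\psi=\sum_{l\ge j}\psi_l\in W^1_0(\Omega),
\]
where $g_l\in C_c^\infty(\Omega)$, $\psi_l\in W^2(\Omega)$, and
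\begin{equation}
\label{pieces}
\norm{g_l}+\norm{\psi_l}_1+2^{-l}\big(\norm{g_l}_1+\norm{\psi_l}_2\big)\lesssim2^{j-l}.
\end{equation}
The implied constant depends only on $\Omega$.
\end{proposition}

\begin{proof}
Multiply $F$ by a fixed finite partition of unity on $\overline\Omega$. Up to a constant factor, the pieces are still normalized. A piece supported in $\Omega$ can be put into $g_j$. So we may assume that $F$ has compact support in a neighborhood as in Lemma \ref{geometry}(a). All forms below are supported in the support of $F$.

Choose a smooth function $\eta$ with $\eta=1$ on $(-\infty,2]$ and $\eta=0$ on $[3,\infty)$. Put
\[
r_l=x_d-\varphi_l(x'),\qquad\eta_l=\eta(2^lr_l),\qquad a_l=\sigma(dr_l)^{-1},\qquad\Psi_l=r_la_lF .
\]
Above the graph of $\varphi$, the cutoff $\eta_l$ vanishes outside $\Sigma_l$, and it equals $1$ where $x_d-\varphi\le2^{-l}$. It satisfies $\abs{\nabla^m\eta_l}\lesssim2^{lm}$. Also
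\[
\cL\Psi_l=F+R_l,\qquad R_l=r_l\cL(a_lF).
\]

Define the locally finite sum $\psi=\sum_{l\ge j}(\eta_l-\eta_{l+1})\Psi_l$. Summation by parts gives $\psi=\sum_{l\ge j}\psi_l$ and $F-\cL\psi=\sum_{l\ge j}g_l$, where
\[
\psi_j=\eta_j\Psi_j,\qquad g_j=(1-\eta_j)F-\sigma(d\eta_j)\Psi_j-(\eta_j-\eta_{j+1})R_j,
\]
and, for $l>j$,
\[
\psi_l=\eta_l(\Psi_l-\Psi_{l-1}),\qquad g_l=-\sigma(d\eta_l)(\Psi_l-\Psi_{l-1})-(\eta_l-\eta_{l+1})R_l .
\]
Each $g_l$ vanishes near $\partial\Omega$.

The matrix $a_l$ is a smooth function of the bounded vector $\nabla\varphi_l$. By \eqref{flat} and $\beta_l\lesssim1$, we have $\abs{a_l}\lesssim1$ and
\[
\abs{a_l-a_{l-1}}\lesssim\beta_l,\qquad\abs{\nabla^ma_l}+\abs{\nabla^ma_{l-1}}\lesssim2^{lm}\beta_l\quad(m=1,2).
\]
On $\Sigma_l$ we have $\abs{\nabla^mr_l}+\abs{\nabla^mr_{l-1}}\lesssim2^{l(m-1)}$ for $0\le m\le2$. Since
\[
\Psi_l-\Psi_{l-1}=\big((\varphi_{l-1}-\varphi_l)a_l+r_{l-1}(a_l-a_{l-1})\big)F,
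\]
the Leibniz rule shows that on $\Sigma_l$
\begin{align*}
\abs{\nabla^m(\Psi_l-\Psi_{l-1})}&\lesssim2^{l(m-1)}M_l&&(m=0,1,2),\\
\abs{\nabla^m\Psi_l}&\lesssim2^{l(m-1)}(\abs{F}+M_l)&&(m=0,1,2),\\
\abs{\nabla^mR_l}&\lesssim2^{lm}M_l&&(m=0,1).
\end{align*}
Now \eqref{pieces} follows from Lemma \ref{layer}; the second line is needed here only for $l=j$.

It remains to see that $\psi\in W^1_0(\Omega)$. The partial sums
\[
\sum_{l=j}^L(\eta_l-\eta_{l+1})\Psi_l=\sum_{l=j}^L\psi_l-\eta_{L+1}\Psi_L
\]
are test forms. They converge to $\psi$ in $W^1(\Omega)$, by \eqref{pieces} and because $\norm{\eta_{L+1}\Psi_L}_1\lesssim\norm{\abs{F}+M_L}_{L^2(\Sigma_L)}\to0$.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec5}

\subsection{Summation over Scales}

Let $P_0,P_1,\dots$ be a smooth Littlewood--Paley decomposition of the identity on $\CC^n$. Given $f\in W^s(\Omega)$ with $s\ge0$, choose an extension $\widetilde f$ with comparable norm and put $f_j=P_j\widetilde f$. There are numbers $b_j\approx\norm{f_j}_{L^2(\CC^n)}$ such that $f_j$ is $b_j$ times a form normalized at scale $j$, and
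\begin{equation}
\label{LP}
f=\sum_{j\ge0}f_j\ \text{ in }L^2(\Omega),\qquad\sum_{j\ge0}4^{js}b_j^2\lesssim\norm{f}_s^2 .
\end{equation}
To reassemble the pieces we use a standard fact from real interpolation.

\begin{lemma}
\label{J}
Let $0<s<1$. If $\norm{u_l}+2^{-l}\norm{u_l}_1\le c_l$ for $l\ge0$, then
\[
\Big\lVert\sum_lu_l\Big\rVert_s^2\lesssim\sum_l4^{ls}c_l^2 .
\]
\end{lemma}

\begin{proof}
As $\Omega$ is Lipschitz, it has an extension operator $E$ that is bounded on both $L^2$ and $W^1$, see \cite[Chapter VI]{Ste70}. Then $\norm{P_mEu_l}_{L^2(\CC^n)}\lesssim\min(1,2^{l-m})c_l$, and so
\[
2^{ms}\Big\lVert P_mE\sum_lu_l\Big\rVert_{L^2(\CC^n)}\lesssim\sum_l\min\big(2^{(m-l)s},2^{(l-m)(1-s)}\big)\,2^{ls}c_l .
\]
Young's inequality for sequences completes the proof.
\end{proof}

\subsection{The $W^s$ Boundedness}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $0<s<1$. By \eqref{hodge}, it is enough to treat $T\in\{\cB,\cS,\cS^*\}$. For $\psi\in W^1_0(\Omega)$, the form $\vartheta\psi=\dbar^*\psi$ is orthogonal to $\ker\dbar$. Hence
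\begin{equation}
\label{explicit}
\cB\cL\psi=\dbar\psi,\qquad\cS\cL\psi=\psi-\cB\psi,\qquad\cS^*\cL\psi=\cB\psi^+,
\end{equation}
where $\psi^+$ is the part of $\psi$ of positive degree.

Let $F$ be normalized at scale $j$, and decompose it by Proposition \ref{bell}. We claim that
\begin{equation}
\label{TF}
TF=\sum_{l\ge j}u_l\quad\text{with}\quad\norm{u_l}+2^{-l}\norm{u_l}_1\lesssim2^{j-l}.
\end{equation}
For $T=\cB$, take $u_l=\cB g_l+\dbar\psi_l$ and use Theorem \ref{zero} and \eqref{pieces}. For $T=\cS$ or $\cS^*$, take $u_j=Tg_j+T\cL\psi$, and $u_l=Tg_l$ for $l>j$. The extra term is harmless, since $\norm{T\cL\psi}_1\lesssim\norm{\psi}_1\lesssim1$ by \eqref{explicit} and Theorem \ref{zero}.

Now let $f\in W^s(\Omega)$, apply \eqref{TF} to every term of \eqref{LP}, and collect the terms with the same index $l$. The double series converges absolutely in $L^2$. We obtain $Tf=\sum_lv_l$ with
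\[
2^{ls}\big(\norm{v_l}+2^{-l}\norm{v_l}_1\big)\lesssim\sum_{j\le l}2^{-(l-j)(1-s)}\,2^{js}b_j .
\]
Since $s<1$, the $\ell^2$ norm of the right side is at most a constant times $\norm{f}_s$. By Lemma \ref{J}, we conclude that $\norm{Tf}_s\lesssim\norm{f}_s$.
\end{proof}

\subsection{The Gain of Half a Derivative}

\begin{proof}[Proof of Theorem \ref{gain}]
By Proposition \ref{limit}, the estimates \eqref{half} hold on $\Omega$. Decompose $f$ as in \eqref{LP}. Proposition \ref{bell}, the first estimate in \eqref{half}, and \eqref{explicit} give
\[
\norm{\cS f_j}_1\lesssim b_j\Big(1+\sum_{l\ge j}2^{j-l}2^{l/2}\Big)\lesssim2^{j/2}b_j .
\]
For $j\ge1$, write $f_j=\sum_m\partial_mG_m$ with $G_m=4\dbar_m\Delta^{-1}f_j$. Then $\norm{G_m}_{L^2(\CC^n)}\lesssim2^{-j}b_j$ and $\norm{G_m}_{W^1(\CC^n)}\lesssim b_j$. So the second estimate in \eqref{half} gives
\[
\norm{\cS f_j}\lesssim2^{-j/2}b_j,
\]
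and this is trivial for $j=0$. We now apply Lemma \ref{J} to $u_j=\cS f_j$, with the exponent $s+1/2<1$:
\[
\norm{\cS f}_{s+1/2}^2\lesssim\sum_j4^{j(s+1/2)}2^{-j}b_j^2\lesssim\norm{f}_s^2 .\qedhere
\]
\end{proof}

\section{Failure at the Endpoint}
\label{sec6}

\subsection{A Hardy Inequality at the Corner}

Let $\Omega$ be as in Theorem \ref{sharp}, and write $z=(z_1,z')$. After a unitary map and a translation, the two centers are $(p_1,0)$ and $(p_2,0)$, and both spheres pass through the origin. Then
\[
\Omega=\{\abs{z'}^2<r(z_1)\},\qquad r(\zeta)=\ell(\zeta)-\abs{\zeta}^2,\qquad\ell(\zeta)=\min_{i=1,2}2\operatorname{Re}(\zeta\overline{p}_i).
\]
By transversality, $p_1$ and $p_2$ are linearly independent over $\RR$. After a rotation,
\[
\{\ell>0\}=\{\abs{\arg\zeta}<\alpha\}\quad\text{with}\quad0<\alpha<\pi/2 .
\]

The following inequality fails for general functions in $W^1(\Omega)$, and we will exploit this difference.

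\begin{lemma}
\label{hardy}
If $h\in W^1(\Omega)$ is holomorphic and depends only on $z_1$, then $\norm{h/z_1}\lesssim\norm{h}_1$.
\end{lemma}

\begin{proof}
By dilating about an interior point of the $z_1$-axis, we may assume that $h$ is smooth on $\overline\Omega$. Let $V=\{r>0\}\subset\CC$. For functions of $z_1$, integration over $\Omega$ is a constant multiple of integration over $V$ against $r^{n-1}dA$.

In polar coordinates $\zeta=te^{i\phi}$ we have $t\,\partial r/\partial t=r-t^2$. Each ray from the origin that meets $V$ does so in a segment, and $r$ vanishes at both of its ends. Integrating $\partial(\abs{h}^2r^{n-1})/\partial t$ with respect to $dt\,d\phi$, we find
\[
\int_V\frac{\abs{h}^2}{\abs{\zeta}^2}r^{n-1}dA\le\int_V\abs{h}^2r^{n-2}dA+\frac2{n-1}\int_V\frac{\abs{h}\abs{h'}}{\abs{\zeta}}r^{n-1}dA .
\]
The left side is finite, since $r\lesssim\abs{\zeta}$ on $V$. By the coarea formula for $\abs{z'}^2-r(z_1)$, the first term on the right is comparable to the integral of $\abs{h}^2$ over $\partial\Omega$. The trace theorem bounds it by a constant times $\norm{h}_1^2$. Thus $\norm{h/z_1}^2\lesssim\norm{h}_1^2+\norm{h/z_1}\norm{h}_1$.
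\end{proof}

\subsection{The Scaling Argument}

\begin{proof}[Proof of Theorem \ref{sharp}]
The range $s<1$ is covered by Theorem \ref{main}. Boundedness for some $s>1$ would imply boundedness for $s=1$, by interpolation with $L^2$. So suppose that $\cB$ is bounded on $W^1(\Omega)$.

For $\chi\in C_c^\infty(\CC)$, $F\in C_c^\infty(\RR)$ and $M=n+3$, put
\[
f_\epsilon(z)=\chi(z_1/\epsilon)F(\abs{z'}^2/\epsilon),\qquad g_\epsilon(z)=\epsilon^{-2}(1+z_1/\epsilon)^{-M}.
\]
The function $g_\epsilon$ is bounded and holomorphic on $\Omega$. The function $\cB f_\epsilon$ is holomorphic and invariant under the rotations $z'\mapsto e^{it}z'$, so it depends only on $z_1$. By Lemma \ref{hardy},
\begin{equation}
\label{test}
\abs{(f_\epsilon,g_\epsilon)}=\abs{(\cB f_\epsilon,g_\epsilon)}\le\norm{(\cB f_\epsilon)/z_1}\norm{z_1g_\epsilon}\lesssim\norm{f_\epsilon}_1\norm{z_1g_\epsilon}.
\end{equation}

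Substitute $z_1=\epsilon\zeta$ and $z'=\epsilon^{1/2}\zeta'$. The Jacobian is $\epsilon^{n+1}$. As $\epsilon\to0$, the rescaled domains $\{\abs{\zeta'}^2<\ell(\zeta)-\epsilon\abs{\zeta}^2\}$ increase to $\Omega_0=\{\abs{\zeta'}^2<\ell(\zeta)\}$. We get
\[
\norm{z_1g_\epsilon}^2\lesssim\epsilon^{n-1},\qquad\norm{f_\epsilon}_1^2\le\epsilon^{n-1}\big(C_F\norm{\nabla\chi}_{L^2(\CC)}^2+O(\epsilon)\big),
\]
where $C_F$ does not depend on $\chi$. Divide \eqref{test} by $\epsilon^{n-1}$ and let $\epsilon\to0$. This gives
\[
\bigg|\int_{\Omega_0}\chi(\zeta)F(\abs{\zeta'}^2)(1+\overline\zeta)^{-M}\bigg|\le C_F'\norm{\nabla\chi}_{L^2(\CC)} .
\]

Now take $\chi(\zeta)=\eta\big((\log\abs{\zeta})/K\big)$, where $\eta$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. As $K\to\infty$, we have $\chi\to1$ boundedly, while $\norm{\nabla\chi}_{L^2(\CC)}^2=O(1/K)$. By dominated convergence,
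\[
\int_{\CC^{n-1}}F(\abs{\zeta'}^2)\,\overline{I(\abs{\zeta'}^2)}\,d\zeta'=0,\qquad\text{where}\quad I(t)=\int_{\{\ell>t\}}(1+\zeta)^{-M}dA .
\]
As $F$ is arbitrary and $I$ is continuous on $[0,\infty)$, it follows that $I(0)=0$. On the other hand, rotating each ray to the positive axis by Cauchy's theorem, we find
\[
I(0)=\int_{-\alpha}^{\alpha}e^{-2i\phi}\,d\phi\int_0^\infty\frac{t\,dt}{(1+t)^M}=\frac{\sin2\alpha}{(M-1)(M-2)} .
\]
This is not zero, because $0<\alpha<\pi/2$. The contradiction proves the theorem.
\end{proof}

\begin{remark}
Theorem \ref{sharp} concerns the Bergman projection only. We do not know whether $N$ and $\dbar^*N$ are bounded on $W^1$ of every bounded convex domain.
\end{remark}

\end{document}
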